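\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[FROM CONCENTRATION TO LOG-SOBOLEV INEQUALITIES]{FROM GAUSSIAN CONCENTRATION TO TALAGRAND AND LOGARITHMIC SOBOLEV INEQUALITIES FOR LATTICE SYSTEMS.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For Gibbs measures with finite range interaction on $\Z^d$, and more generally on uniformly hyperfinite graphs, we prove that Gaussian concentration implies the logarithmic Sobolev inequality. For continuous spins, $T_1$, $T_2$ and log-Sobolev are therefore equivalent, with no restriction on the constants and no dependence on the volume. For attractive interactions these inequalities hold exactly when the model is weakly mixing. In every dimension $d\ge2$, the Ising model satisfies the logarithmic Sobolev inequality if and only if $h\neq0$ or $\beta<\beta_c$, and the Potts model does if and only if $\beta<\beta_c$.
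\end{abstract}

\maketitle

\section{\bf Introduction, framework and main results.}\label{I}

Let $W_p$ denote the Wasserstein distance and $H(\nu,\mu)$ the relative entropy. A probability measure $\mu$ satisfies $T_p(C)$ when $W_p(\nu,\mu)\le\sqrt{2C\,H(\nu,\mu)}$ for every $\nu$. On a Riemannian manifold one has \cite{OV,BGL}
$$\text{logarithmic Sobolev inequality}\quad\Longrightarrow\quad T_2\quad\Longrightarrow\quad T_1,$$
and $T_1$ amounts to Gaussian concentration of Lipschitz functions \cite{BG}. Neither arrow can be reversed, even on the line \cite{DGW,CG06,Go}. Under a curvature bound there is the following converse. It goes back to Wang \cite{Wa} and Otto and Villani \cite{OV}, and its dimension free form is due to E.~Milman.

\begin{theorem}\label{known} \cite{Mi}, (also see \cite{GRS}) \quad
Let $\mu=e^{-V}dx$ on $\R^n$ with $\mathrm{Hess}\,V\ge-K$, $K\geq0$. If $\mu$ satisfies $T_1(C)$ and $KC<1$, then it satisfies a logarithmic Sobolev inequality whose constant depends only on $K$ and $C$.
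\end{theorem}

Cattiaux and Guillin \cite{CG03} draw attention to two problems: whether the three inequalities remain equivalent without a restriction such as $KC<1$, and how to decide whether a given measure satisfies $T_2$. For general potentials the restriction cannot be removed (Remark \ref{meanfield}). For a Gibbs measure, $K$ grows with the inverse temperature, so that Theorem \ref{known} is a high temperature statement. The purpose of this paper is to study both problems for Gibbs measures at all temperatures. The locality of the interaction will replace the restriction on the constants.
\medskip

Let $G$ be a finite or countable graph of degree at most $\Delta$. We write $i\sim j$ for neighbours, $B(i,R)$ for closed balls and $\partial\Lambda$ for the outer boundary of $\Lambda\subset G$. Let $S$ be a Polish space and $\mu$ a \emph{Markov field} on $S^G$: for finite $\Lambda$, the conditional law $\mu_\Lambda^x$ of the spins in $\Lambda$ given the other ones depends only on $x_{\partial\Lambda}$. The marginal on $\Lambda$ is denoted by $\mu|_\Lambda$. A function is \emph{local} if it depends on finitely many spins. We consider two cases.
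\smallskip

{\bf (C)} $S$ is a complete connected Riemannian manifold or a compact interval, with distance $\varrho$, and $\nabla_i$ is the gradient in $x_i$. The $\mu_\Lambda^x$ are absolutely continuous, and there are finite constants $J$ and $c(R)$ such that for all $x,y$, all sites $i$ and all balls $B$ of radius $R$,
\begin{align}
H(\mu_i^x,\mu_i^y)&\le J\sum_{j\sim i}\varrho^2(x_j,y_j),\label{K}\\
\Ent_{\mu_B^x}(g^2)&\le c(R)\int\sum_{j\in B}|\nabla_jg|^2\,d\mu_B^x.\label{L}
\end{align}

{\bf (D)} $S$ is finite and $\mu_i^x(s)\ge\delta>0$ for all $i,x,s$. Here we set $|\nabla_ig|^2(x)=\sum_s(g(x^{i,s})-g(x))^2$, where $x^{i,s}$ is $x$ with $x_i$ replaced by $s$.
\smallskip

Nothing is required about the size of $J$ or the growth of $c(R)$. By the Holley--Stroock lemma, \eqref{L} is automatic in case (D). Both \eqref{K} and \eqref{L} hold at every temperature for compact spins with uniformly Lipschitz interactions, and for the lattice $\varphi^4$ model.

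Put $|\nabla g|^2=\sum_i|\nabla_ig|^2$. The two properties to be compared concern bounded local Lipschitz functions $g$:
\begin{align*}
{\bf(L.S.I)}\qquad&\Ent_\mu(g^2)\le2C\int|\nabla g|^2\,d\mu,\\
{\bf(G.C)}\qquad&\int e^{\lambda(g-\mu(g))}\,d\mu\le e^{\sigma^2\lambda^2/2}\quad\text{for all }\lambda\in\R,\text{ whenever }|\nabla g|\le1.
\end{align*}
In case (C), $T_p(C)$ means that every finite marginal satisfies it for the distance $(\sum_i\varrho^2(x_i,y_i))^{1/2}$, and $W_2(\nu,\mu)$ stands for $\sup_\Lambda W_2(\nu|_\Lambda,\mu|_\Lambda)$. Then (G.C) is $T_1(\sigma^2)$.

The graph is \emph{uniformly hyperfinite} if for every $\eta>0$ there are $\ell(\eta)<\infty$ and a random set $W\subset G$ such that $\PP(i\in W)\le\eta$ for all $i$, and every component of $G\setminus W$ has diameter at most $\ell(\eta)$. Taking for $W$ a randomly translated grid of walls shows that this holds, with a common function $\ell$, for $\Z^d$ with edges of bounded length, its subgraphs and its tori.

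\begin{theorem}\label{A}
Let $G$ be uniformly hyperfinite, and let $\mu$ be as in (C) or (D). Then (G.C) and (L.S.I) are equivalent. The log-Sobolev constant is bounded in terms of $\sigma$, $\Delta$, $\ell(\cdot)$, and of $J,c(\cdot)$ in case (C) or $|S|,\delta$ in case (D). In particular, in case (C), the inequalities $T_1$, $T_2$ and (L.S.I) are equivalent.
\end{theorem}

Behind this result is an HWI inequality in which the curvature term is arbitrarily small (Proposition \ref{HWI}).
\medskip

We turn to the second problem. A \emph{lattice model} is a translation invariant finite range potential on $\Z^d$, where either $S$ is finite, or $S$ is compact as in (C) and the potential is Lipschitz. Two sites are neighbours when their $\ell^\infty$ distance is at most the range. All its Gibbs measures, on $\Z^d$ and on large tori $(\Z/n\Z)^d$, satisfy (C) or (D) with common constants. The model is \emph{attractive} if $S\subset\R$ and $\mu_i^x$ is stochastically increasing in $x$. It is \emph{weakly mixing} if, for some $C,c>0$ and all $L,x,y$,
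$${\bf(W.M)}\qquad\big\|\mu^x_{B(0,L)}|_{B(0,L/2)}-\mu^y_{B(0,L)}|_{B(0,L/2)}\big\|_{TV}\le Ce^{-cL}.$$

Stroock and Zegarlinski \cite{SZ} proved that (L.S.I), required uniformly over all volumes \emph{and all boundary conditions}, is equivalent to strong mixing. Strong mixing also controls the influence of a boundary spin along the boundary. For squares in the plane it follows from (W.M) \cite{MOS}, but in higher dimension it can be destroyed by a surface phase transition \cite{Sh}. For attractive systems, Martinelli and Olivieri \cite{MO} showed that (W.M) is enough for exponential ergodicity of the Glauber dynamics, while their logarithmic Sobolev inequality needs strong mixing on cubes. The next theorem identifies (W.M) as the exact condition.

\begin{theorem}\label{B} Consider a lattice model.
\begin{enumerate}
\item If one of its Gibbs measures on $\Z^d$ satisfies (G.C), then (W.M) holds.
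\item If the model is attractive and (W.M) holds, then (L.S.I) holds for the unique Gibbs measure on $\Z^d$, and on the tori with a constant independent of their size.
\end{enumerate}
Hence, for attractive models, (W.M), (G.C), (L.S.I) and, for continuous spins, $T_2$ are all equivalent.
\end{theorem}

The method also applies to the Potts model, which is not attractive. We use the nearest neighbour weights $\exp(\beta\sum x_ix_j+h\sum x_i)$ for the Ising model and $\exp(\beta\sum\mathbf 1_{x_i=x_j})$ for the Potts model, with $\beta\ge0$.

\begin{theorem}\label{P} Let $d\ge2$.
\begin{enumerate}
\item A Gibbs measure of the Ising model on $\Z^d$ satisfies (L.S.I) if and only if $h\ne0$ or $\beta<\beta_c(d)$.
\item A Gibbs measure of the $q$-state Potts model on $\Z^d$, $q\ge2$, satisfies (L.S.I) if and only if $\beta<\beta_c(q,d)$.
\end{enumerate}
For these parameters, (L.S.I) also holds uniformly on the tori.
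\end{theorem}

For the Ising model with $\beta<\beta_c$ the inequality is known \cite{DSS,BD}, and the planar cases follow from \cite{MOS} and known mixing estimates. To our knowledge, the full ranges $h\ne0$ in (1) and $\beta<\beta_c$, $q\geq3$, in (2) are new for $d\ge3$. The equilibrium estimates we need are due to Ott \cite{Ott} and to Duminil-Copin, Raoufi and Tassion \cite{DRT}. Among the closest results, Blanca et al.\ \cite{Bl} derive entropy inequalities from couplings that contract under all boundary conditions, and Gheissari and Sinclair \cite{GS} derive fast mixing of the random-cluster dynamics on tori from weak mixing.
\medskip

Several ideas are borrowed. Marton \cite{Ma} combined Gibbs samplers and $W_2$ to prove (L.S.I) for weak interactions. The step from concentration to a defective $T_2$ inequality comes from \cite{GRS}. Lemma \ref{contract} rests on the principle of Caputo, M\"unch and Salez \cite{CMS,CS} that $W_1$ and $W_\infty$ bounds together contract entropy. Lemma \ref{mono} is the recursion of \cite{MO}, in the space-time form of Harel and Spinka \cite{HS}. We prove the versions we use. For standard facts on entropy (tensorization and the lemmas of Holley--Stroock, Rothaus and Herbst) see \cite{Book}.

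Section \ref{II} contains the HWI inequality. Theorems \ref{A}, \ref{B} and \ref{P} are proved in Sections \ref{III}, \ref{IV} and \ref{V}.

\section{\bf Local circuits and a modified HWI inequality.}\label{II}

Let $\mu$ be any Markov field. For finite $\Lambda$, let $E_\Lambda$ be the kernel that resamples $x_\Lambda$ from $\mu_\Lambda^x$. For bounded local $f\ge0$ write $\Ent f=\Ent_\mu(f)$ and
$$\Ent_\Lambda f=\Ent f-\Ent E_\Lambda f=\int f\log\frac f{E_\Lambda f}\,d\mu,\qquad D_R(f)=\sum_{i\in G}\Ent_{B(i,R)}f.$$
By Jensen's inequality $\Ent_\Lambda f$ increases with $\Lambda$. It vanishes when $f$ does not depend on $x_\Lambda$. Under \eqref{L},
\begin{equation}\label{DR}
D_R(g^2)\le c(R)(\Delta+1)^R\int|\nabla g|^2\,d\mu.
\end{equation}

A \emph{move} on a finite set $A$ is a Markov kernel, symmetric in $L^2(\mu)$, which changes only $x_A$, according to a law that depends only on $x_{A\cup\partial A}$. An example is $E_A$. Moves on sets at distance at least $2$ commute. A \emph{layer} of range $r$ is a product of moves on sets $A_a$ of diameter at most $r$, at mutual distances at least $2$. A \emph{circuit} of depth $m$ and range $r$ is a product $Q=K_1\cdots K_m$ of such layers. Its adjoint is the circuit $Q^*=K_m\cdots K_1$, and $(f\mu)Q=(Q^*f)\mu$.

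\begin{lemma}\label{loss}
For such a circuit, $\Ent f-\Ent Q^*f\le m\,D_{m(r+1)}(f)$.
\end{lemma}

\begin{proof}
By telescoping, it suffices to show for one layer $K=\prod_aK_a$ that
$$\Ent f-\Ent Kf\le D_r(f)\qquad\text{and}\qquad D_R(Kf)\le D_{R+r+1}(f).$$
Since $f$ is local, we may assume that there are finitely many moves. If $A_a\subset\Lambda$ then $K_aE_\Lambda=E_\Lambda$, and taking adjoints, $E_\Lambda K_a=E_\Lambda$.

Let $A=\bigcup_aA_a$. Then $\Ent Kf\ge\Ent E_AKf=\Ent E_Af$. As $\mu_A^x$ is the product of the $\mu_{A_a}^x$, tensorization gives $\Ent_Af\le\sum_a\Ent_{A_a}f\le D_r(f)$. This is the first inequality.

Next, let $B=B(i,R)$ and let $B'$ be the union of $B$ and of all the $A_a$ within distance $1$ of $B$. Each $A_a$ is either contained in $B'$ or at distance at least $2$ from it, so $K$ commutes with $E_{B'}$. Since a Markov kernel decreases relative entropy,
$$\Ent_BKf\le\Ent_{B'}Kf=\int Kf\log\frac{Kf}{KE_{B'}f}\,d\mu\le\Ent_{B'}f.$$
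Finally $B'\subset B(i,R+r+1)$, and we sum over $i$.
\end{proof}

Fix a proper colouring of $G$ by $1,\dots,k$, where $k=\Delta+1$. The \emph{sweep} $P$ is the circuit of depth $k$ whose $l$-th layer applies $E_i$ at all sites $i$ of colour $l$. Call $U\subset G$ \emph{closed} if, with each site, it contains all the neighbours of smaller colour. For finite closed $U$,
\begin{equation}\label{sweep}
P(x,\cdot)|_U(dy)=\prod_{i\in U}\mu_i^{[y,x]}(dy_i),
\end{equation}
where, in the $i$-th factor, $[y,x]$ equals $y$ at the neighbours of smaller colour and $x$ at the other neighbours.

\begin{lemma}\label{walls}
Let $G$ be uniformly hyperfinite, $\eta>0$ and $R=(k+1)(\ell(\eta)+1)$. Let $\nu=f\mu$ be a probability measure with $f$ bounded and local. There are a finite set $\Lambda$ and a random closed set $U\subset\Lambda$, with $\PP(i\in U)\le k^k\eta$ for all $i$, such that
$$H(\nu,\mu)\le(k+1)D_R(f)+H\big((\nu P)|_U,(\mu P)|_U\big).$$
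\end{lemma}

\begin{proof}
Take $W$ as in the definition of hyperfiniteness. Let $Q$ be $P$ followed by the layer that resamples every component of $G\setminus W$. Then $Q^*f$ depends only on the spins in $W\cap\Lambda_0$, for some deterministic finite $\Lambda_0$. Being a conditional expectation of $P^*f$, it is the density of $(\nu P)|_{W\cap\Lambda_0}$ with respect to $\mu|_{W\cap\Lambda_0}$.

Let $U$ be the smallest closed set containing $W\cap\Lambda_0$. Since $\mu P=\mu$, we have $\Ent Q^*f\le H((\nu P)|_U,(\mu P)|_U)$, and Lemma \ref{loss} gives the inequality. Every site of $U$ is within distance $k$ of $W\cap\Lambda_0$, and $|B(i,k)|\le k^k$. This gives the remaining assertions.
\end{proof}

\begin{proposition}\label{HWI}
In case (C), on a uniformly hyperfinite graph, for every $\varepsilon>0$ there is $R=R(\varepsilon,J,\Delta,\ell)$ such that for all $\nu=f\mu$ as above,
$$H(\nu,\mu)\le\varepsilon\,W_2^2(\nu,\mu)+(k+1)D_R(f).$$
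\end{proposition}

\begin{proof}
By \eqref{sweep}, the chain rule for relative entropy and \eqref{K},
$$H\big(P(x,\cdot)|_U,P(x',\cdot)|_U\big)\le J\sum_{i\in U}\sum_{j\sim i}\varrho^2(x_j,x'_j).$$
Integrate against an optimal coupling of the marginals of $\nu$ and $\mu$ on $\Lambda\cup\partial\Lambda$. This coupling does not depend on $U$. Joint convexity of $H$ then yields
$$\E\,H\big((\nu P)|_U,(\mu P)|_U\big)\le J\Delta k^k\eta\,W_2^2(\nu,\mu).$$
Choose $\eta$ with $J\Delta k^k\eta\le\varepsilon$ in Lemma \ref{walls}.
\end{proof}

\section{\bf Gaussian concentration and the proof of Theorem \ref{A}.}\label{III}

\begin{lemma}\label{defect}
If a probability measure $\mu$ on a Polish space $(E,\varrho)$ satisfies $T_1(\sigma^2)$, then $W_2^2(\nu,\mu)\le16\sigma^2(H(\nu,\mu)+2)$ for all $\nu$.
\end{lemma}

\begin{proof}
Let $\mu(A)\ge1/2$ and $u=\varrho(\cdot,A)$. Gaussian concentration gives $\mu(u)^2\le2\sigma^2\log2$ and $\int e^{(u-\mu(u))^2/4\sigma^2}d\mu\le\sqrt2$. By the entropy inequality,
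\begin{equation}\label{dist}
\int\varrho^2(\cdot,A)\,d\nu\le8\sigma^2\big(H(\nu,\mu)+\log2\big).
\end{equation}
Let $a,b$ be bounded continuous functions with $a(x)\le b(y)+\varrho^2(x,y)$. Set $h(z)=\inf_y\{b(y)+2\varrho^2(z,y)\}$ and let $m$ be a median of $h$ under $\mu$. Since $a(x)\le h(z)+2\varrho^2(x,z)$ for all $z$,
$$a\le m+2\varrho^2(\cdot,\{h\le m\}),\qquad b\ge m-2\varrho^2(\cdot,\{h\ge m\}).$$
Using \eqref{dist} for $\nu$ and for $\mu$ we get $\nu(a)-\mu(b)\le16\sigma^2(H(\nu,\mu)+2\log2)$. Kantorovich duality concludes.
\end{proof}

The next lemma is the main step. For discrete spins we first factor the sweep through a Euclidean space, where Lemma \ref{defect} can be used.

\begin{lemma}\label{main}
In the setting of Theorem \ref{A}, assume (G.C). There is $R$, depending only on the listed parameters, such that for every probability measure $\nu=f\mu$ with $f$ bounded and local,
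$$H(\nu,\mu)\le\tfrac18\big(H(\nu,\mu)+2\big)+(k+1)D_R(f).$$
\end{lemma}

\begin{proof}
In case (C), apply Lemma \ref{defect} to the finite marginals and take $\varepsilon=1/(128\sigma^2)$ in Proposition \ref{HWI}. We now consider case (D), with $\Lambda$ and $U$ as in Lemma \ref{walls}.
\smallskip

\emph{Factorization.} For a site $i$, let $(e_\xi)$ be the canonical basis of $\R^{S^{\partial i}}$, and let $\gamma_i$ be a standard Gaussian vector in this space, the $\gamma_i$ being independent. Define the probability vector $p(z)$ by $p_\xi(z)=e^{z_\xi}/\sum_{\xi'}e^{z_{\xi'}}$. The stochastic matrix $\Theta$ with rows $\E\,p(Me_\xi+\gamma_i)$ tends to the identity as $M\to\infty$. Hence we can fix $M=M(|S|,\Delta,\delta)$ such that $w(z)=p(z)\Theta^{-1}$ satisfies $\|w(z)-p(z)\|_1\le\delta/2$ for all $z$. The map $w$ is Lipschitz, and
$$\sum_\xi w_\xi(z)=1,\qquad\E\,w(Me_\xi+\gamma_i)=e_\xi.$$

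Let $T(x,\cdot)$ be the law of $z=(Me_{x_{\partial i}}+\gamma_i)_{i\in\Lambda}$, and put
$$T_U(z,y)=\prod_{i\in U}\Big(\sum_\xi w_\xi(z_i)\,\mu_i^{[y,\xi]}(y_i)\Big),\qquad y\in S^U.$$
As a function of $y_i$, the $i$-th factor is a probability vector with entries at least $\delta/2$, and it is Lipschitz in $z_i$. So $T_U$ is a Markov kernel. By the chain rule and the bound of relative entropy by $\chi^2$,
\begin{equation}\label{KU}
H\big(T_U(z,\cdot),T_U(z',\cdot)\big)\le J'\sum_{i\in U}|z_i-z_i'|^2,\qquad J'=J'(|S|,\Delta,\delta).
\end{equation}
By independence of the $\gamma_i$ and \eqref{sweep}, $TT_U(x,\cdot)=P(x,\cdot)|_U$.
\smallskip

\emph{Concentration of $\mu T$.} Let $F$ be $1$-Lipschitz for the Euclidean norm and $g=TF$. Fix $x$, and let $L_{j,s}$ be the density of $T(x^{j,s},\cdot)$ with respect to $T(x,\cdot)$. Then
$$g(x^{j,s})-g(x)=\int(F-g(x))(L_{j,s}-1)\,dT(x,\cdot).$$
The variable $L_{j,s}-1$ is centred, has variance at most $e^{2\Delta M^2}$, and depends only on $(z_i)_{i\sim j}$. Two such variables are orthogonal if their sites are at distance more than $2$. Their Gram matrix therefore has norm at most $A=|S|(\Delta^2+1)e^{2\Delta M^2}$. Since $F$ has variance at most $1$ under $T(x,\cdot)$, we obtain $|\nabla g|^2\le A$. Gaussian concentration for $T(x,\cdot)$, followed by (G.C) for $g$, shows that $\mu T$ satisfies $T_1(1+A\sigma^2)$.
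\smallskip

\emph{Conclusion.} Integrate \eqref{KU} against an optimal coupling of $\nu T$ and $\mu T$, and average over $U$. Lemma \ref{defect} and $H(\nu T,\mu T)\le H(\nu,\mu)$ give
$$\E\,H\big((\nu P)|_U,(\mu P)|_U\big)\le16J'k^k\eta\,(1+A\sigma^2)\big(H(\nu,\mu)+2\big).$$
It remains to take $\eta$ small in Lemma \ref{walls}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Assume (G.C). By Lemma \ref{main}, \eqref{DR} and homogeneity, there is $C_0$, depending only on the listed parameters, with
\begin{equation}\label{DLSI}
\Ent g^2\le C_0\int|\nabla g|^2\,d\mu+\frac27\int g^2\,d\mu.
\end{equation}
If $\mu(g\ne0)\le1/2$, Jensen's inequality gives $\Ent g^2\ge\log2\int g^2d\mu$, and $\log2-2/7>1/3$. Apply this to $(g-m)_+$ and $(g-m)_-$, where $m$ is a median of $g$. In both cases (C) and (D) the squared gradients of these two functions add up to at most $|\nabla g|^2$. Hence $\Var_\mu g\le3C_0\int|\nabla g|^2d\mu$. Rothaus' inequality
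$$\Ent g^2\le\Ent(g-\mu(g))^2+2\Var_\mu g$$
and \eqref{DLSI} now give (L.S.I).

Conversely, in case (C), (L.S.I) implies $T_2$ and then $T_1$ for each finite marginal. In case (D), exchanging the roles of $x$ and $x^{i,s}$ costs a factor at most $1/\delta$, so that
$$\int|\nabla e^{\lambda g/2}|^2d\mu\le\frac{\lambda^2}4\Big(1+\frac1\delta\Big)\int|\nabla g|^2e^{\lambda g}\,d\mu.$$
Herbst's argument then gives (G.C).
\end{proof}

\begin{remark}\label{meanfield}
A bound on the Hessian cannot replace locality. On $\R^n$ take $V(x)=|x|^2/2+nF(n^{-1}\sum x_i)$, with $F$ smooth and compactly supported. Choose $F$ so that $u(s)=s^2/2+F(s)$ vanishes at $0$, is at least $cs^2$, and has a second strict local minimum. The Hessian of $V$ is bounded uniformly in $n$. After a rotation, $\mu$ is the product of a standard Gaussian measure and of the law proportional to $e^{-nu(t/\sqrt n)}dt$. It satisfies $T_1$ uniformly in $n$ by the integrability criterion of \cite{DGW}. Because of the second well, its Poincar\'e constant is exponentially large.
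\end{remark}

\section{\bf Weak mixing and the proof of Theorem \ref{B}.}\label{IV}

We first show that a circuit which forgets a change of one spin contracts entropy.

\begin{lemma}\label{contract}
Let $\mu$ be a Markov field on a finite graph, $Q$ a circuit of depth $m$ and range $r$, and $N=\max_i|B(i,m(r+1))|$. Suppose that, whenever $x$ and $x'$ differ at one site, $Q(x,\cdot)$ and $Q(x',\cdot)$ have a coupling with at most $1/(4N)$ disagreeing sites on average. Then for all bounded $f\ge0$,
$$\Ent f\le2m\,D_{m(r+1)}(f).$$
\end{lemma}

\begin{proof}
For bounded $g$, let $[g]$ be the supremum of $|g(x)-g(x')|$ over pairs that differ at one site. The hypothesis gives $[Qg]\le[g]/(4N)$. A layer propagates a disagreement by a distance at most $r+1$. So $Q^*(x,\cdot)$ and $Q^*(x',\cdot)$ have a coupling with at most $N$ disagreements almost surely, and $[\log Q^*e^g]\le N[g]$.

Set $\Phi(\nu)=2H(\nu Q,\mu)-H(\nu,\mu)$. Given a probability measure $\nu=e^g\mu$ with $g$ bounded, let $h=\log Q^*e^g$, and let $\nu'=e^{g'}\mu$ be the probability measure proportional to $e^{2Qh}\mu$. Then $[g']\le[g]/2$. Moreover
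$$\Phi(\nu')\ge2\nu'(Qh)-H(\nu',\mu)\ge2\nu(Qh)-H(\nu,\mu)=\Phi(\nu).$$
The first inequality holds because $\mu(e^h)=1$, and the second is the Gibbs variational principle.

Iterating $\nu\mapsto\nu'$ produces densities that tend uniformly to $1$, since the graph is finite. Along this sequence $\Phi$ is nondecreasing and tends to $0$. Thus $\Phi(\nu)\le0$. This means that $\Ent Q^*f\le\frac12\Ent f$ for $f=e^g$, hence for every bounded $f\geq0$ by homogeneity and approximation. Lemma \ref{loss} concludes.
\end{proof}

Since $N$ grows only polynomially with $m$ and $r$ on a lattice, it will be enough to forget at a rate faster than any power. We obtain such a rate in two settings, both on a torus.
\smallskip

(a) An attractive lattice model. The sites are ordered by colour, and $\mu^\pm_\Lambda$ are the measures in $\Lambda$ with maximal and minimal boundary conditions.

(b) The random-cluster model with $q\ge1$ and $0<p<1$, see \cite{Gr}. The ``sites'' are the edges of the torus, in an arbitrary order, two of them being neighbours if they share an endpoint, and $S=\{0,1\}$. The measure $\mu^-_\Lambda$ is free. The measure $\mu^+_\Lambda$ is wired: all vertices incident to an edge outside $\Lambda$ are identified. Given the other edges, an edge is open with probability $p$ if its endpoints are connected without it, and with probability $\hat p=p/(p+q(1-p))\le p$ otherwise.
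\smallskip

A \emph{$\pm$ chain in $\Lambda$} resamples the sites of $\Lambda$ one after the other from the conditional laws of $\mu_\Lambda^\pm$. One unit of time is one pass through $\Lambda$. We drive all chains by the same independent uniform variables, one for each site and time, through quantile functions. Both settings have the following \emph{comparison property}. For $\Lambda\subset\Lambda'$, a $+$ chain in $\Lambda$ that starts above a chain of either sign in $\Lambda'$ stays above it on $\Lambda$, and symmetrically for a $-$ chain.

Also, all one site conditional laws are bounded below by $\delta$ times a fixed probability measure, for some $\delta>0$. So a $\pm$ chain in $\Lambda$ is at time $t$ within $(1-\delta^{|\Lambda|})^t$ of $\mu_\Lambda^\pm$ in total variation. Letting $t\to\infty$ shows that $\mu_{\Lambda'}^\pm|_\Lambda$ lies stochastically between $\mu^-_\Lambda$ and $\mu^+_\Lambda$.

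Let $X^{+,\Lambda}$ and $X^{-,\Lambda}$ be the $+$ and $-$ chains started from the maximal and minimal configurations, and define
\begin{align*}
a_n&=\max_i\E\big[X_n^{+,B(i,n)}(i)-X_n^{-,B(i,n)}(i)\big],\\
\psi(L)&=\max_i\big[\mu^+_{B(i,L)}(x_i)-\mu^-_{B(i,L)}(x_i)\big].
\end{align*}
By comparison, the expectation in $a_n$ decreases when the time or the radius increases, and $\psi$ is nonincreasing.

\begin{lemma}\label{mono}
If $\psi(L)\le C_1e^{-c_1L}$ for all $L$, then $a_n\le C\exp(-cn^{1/3})$. The constants $C,c>0$ depend only on $C_1,c_1$ and the model, and not on the size of the torus or, in (b), on the order.
\end{lemma}

\begin{proof}
We begin with an observation in setting (a). Run one pass from $x$ and from $x'$, coupling each pair of updates optimally in total variation. Then the results $Y,Y'$ satisfy
\begin{equation}\label{TV}
\PP(Y_i\ne Y_i')\le C\sum_{j\in B(i,k)}|x_j-x_j'|.
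\end{equation}
Indeed $\|\mu_i^x-\mu_i^y\|_{TV}\le C\sum_{j\sim i}|x_j-y_j|$, trivially for finite $S$, and by \eqref{K} and Pinsker's inequality otherwise. As $S$ is bounded, \eqref{TV} follows by induction on the colour.

We claim that for $n\ge k$ and $1\le L\le n$,
\begin{equation}\label{rec}
a_{3n}\le CL^da_n^2+\psi(L).
\end{equation}
Fix $i$, and let $B=B(i,L)$, $\Lambda=B(i,3n)$ and $X=X^{+,\Lambda}$. Let $Z$ be a stationary $+$ chain in $\Lambda$. For $j\in B(i,2n)$, comparison with the chains in $B(j,n)$ gives $\E|X_t(j)-Z_t(j)|\le a_n$ for $t\ge n$. Therefore $X_{n+1}$ and $Z_{n+1}$ have a coupling in which they agree on $B$ except with probability at most $CL^da_n$. This is immediate in (b), and follows from \eqref{TV} in (a).

Let $u(x)$ be the mean spin at $i$, after time $n$, of the $+$ chain in $\Lambda$ started from $x$. Let $v(x)$ be the same quantity for the $+$ chain in $B$. The function $v$ is increasing and depends only on $x_B$. Comparison gives $u\le v$. Comparison with the chains in $B(i,n)$ gives $u(x)\le v(x')+a_n$ for all $x,x'$. Hence
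$$\E X_{2n+1}(i)=\E\,u(X_{n+1})\le\E\,v(Z_{n+1})+CL^da_n^2,$$
and $\E\,v(Z_{n+1})\le\mu_B^+(v)=\mu_B^+(x_i)$. The symmetric bound for $X^{-,\Lambda}$ proves \eqref{rec}.

Put $b_j=\exp(-\theta(3/2)^j)$ and $L_j=\lceil2\theta(3/2)^{j+1}/c_1\rceil$. For $\theta$ large enough,
$$CL_j^db_j^2+\psi(L_j)\le b_{j+1}\qquad\text{for all }j\geq0.$$
For $L\le n$ we also have $a_n\le\psi(L)+C(1-\delta^{CL^d})^n$. So there is $n_0\ge\max(k,L_0)$, independent of the torus, with $a_{n_0}\le b_0$. Since $L_j\le3^jn_0$, \eqref{rec} gives $a_{3^jn_0}\le b_j$ by induction. The result follows because $a_n$ is nonincreasing and $3^{1/3}<3/2$.
\end{proof}

On a torus of side $s$, the function $\psi$ is nonincreasing and vanishes for $L\ge Cs$. It is thus enough to check the hypothesis of Lemma \ref{mono} for $L\le cs$, where the balls are those of $\Z^d$.

\begin{proof}[Proof of Theorem \ref{B}]
{\it Part (2).} By (W.M), Lemma \ref{mono} applies on all large tori. Take $Q=P^{n+1}$, so that $N\le Cn^d$. Start from two configurations that differ at one site, and run the first $n$ sweeps with common uniform variables. The results differ on at most $N$ prescribed sites. By comparison, the mean absolute difference at each of them is at most $a_n$. Couple the last sweep as in \eqref{TV}. The mean number of disagreements is then at most $CNa_n$, which is less than $1/(4N)$ for some $n$ independent of the torus.

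Lemma \ref{contract} and \eqref{DR} give (L.S.I) uniformly on the tori. It passes to a weak limit point of the torus measures. Such a limit is a Gibbs measure on $\Z^d$, and by (W.M) there is only one.
\medskip

{\it Part (1).} Let $\mu$ satisfy (G.C). We first check that
\begin{equation}\label{AT}
\Ent f\le C\sum_i\Ent_{\{i\}}f\qquad\text{for bounded local }f\ge0.
\end{equation}
In case (D) this follows from Theorem \ref{A} and the inequality $\Var\sqrt f\le\Ent f$ for the measures $\mu_i^x$. In case (C), Theorem \ref{A} gives $T_2$, and Proposition \ref{HWI} with small $\varepsilon$ gives $\Ent f\le2(k+1)D_R(f)$. On a ball of radius $R$, the measures $\mu_B^x$ have densities bounded above and below with respect to a product measure. So $D_R\le CD_0$ by tensorization and the Holley--Stroock lemma, and \eqref{AT} follows.

The rest is the classical finite speed argument, as in \cite{SZ}. Let $\Lambda=B(0,L)$. By Jensen's inequality, \eqref{AT} holds with the same constant for the marginal $\mu|_\Lambda$ and its own conditional laws. Consider the dynamics that resamples each site at rate one from these laws. It contracts the entropy relative to $\mu|_\Lambda$ by $e^{-t/C}$ in time $t$. Start it from $\mu_\Lambda^x$, whose relative entropy is at most $CL^d$. By Pinsker's inequality, its law at time $t$ is within $CL^{d/2}e^{-t/2C}$ of $\mu|_\Lambda$.

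Couple it with the corresponding stationary dynamics of $\mu_\Lambda^x$, using the same initial state and the same clocks. The two update rules coincide at sites with no neighbour outside $\Lambda$. A disagreement at $j\in B(0,L/2)$ by time $t$ thus requires a path of $l=\lfloor L/2\rfloor$ sites, ending at $j$, whose clocks ring in order. This has probability at most $(\Delta t)^l/l!$, which is at most $e^{-l}$ for $t=l/(e^2\Delta)$. So the marginals of $\mu_\Lambda^x$ and $\mu$ on $B(0,L/2)$ are exponentially close, uniformly in $x$.
\end{proof}

\section{\bf Random clusters and the proof of Theorem \ref{P}.}\label{V}

Let $\Lambda_L=[-L,L]^d$. Let $\theta_L$ be the probability that $0$ is connected to the boundary of $\Lambda_L$ under the wired random-cluster measure of $\Lambda_L$, with $p=1-e^{-\beta}$. We use two equilibrium results.
\begin{itemize}
\item If $\beta<\beta_c(q,d)$, then $\theta_L\le e^{-cL}$ for some $c>0$ \cite{DRT}.
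\item The ferromagnetic Ising model on $\Z^d$ satisfies (W.M) whenever $h\ne0$ \cite{Ott}.
\end{itemize}
The second result and Theorem \ref{B} settle the Ising model with $h\ne0$. The case $h=0$ is the Potts model with $q=2$. It remains to treat the Potts model, and we may assume $\beta>0$.

\begin{proof}[Proof of Theorem \ref{P}, necessity]
By Theorems \ref{A} and \ref{B}, (L.S.I) implies (W.M). Comparing two different constant boundary conditions, we see that $\theta_L$ decays exponentially. Hence the wired probability in $\Lambda_{2L}$ of an open path from $\Lambda_L$ to the boundary tends to $0$. For a fixed large $L$ it remains small at some $\beta'>\beta$. The usual Peierls argument on disjoint cubes, with the comparison of boundary conditions, excludes percolation at $\beta'$. Thus $\beta<\beta_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{P}, sufficiency]
Let $\beta<\beta_c$. In setting (b), the standard coupling of the wired and free measures bounds $\psi(L)$ by the wired probability that the central edge is connected to the boundary. So Lemma \ref{mono} applies. The random-cluster chain is not local, and we replace it by a circuit acting on spins and edges together.

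Fix a large integer $n$, and a torus of side larger than $100n$. The finitely many smaller tori are covered by \eqref{L}. Let
$$\pi(x,\omega)\ \propto\ \prod_{e=uv}\big[(1-p)\mathbf 1_{\omega_e=0}+p\,\mathbf 1_{\omega_e=1}\mathbf 1_{x_u=x_v}\big]$$
be the Edwards--Sokal measure \cite{Gr}. Its marginals are the Potts measure $\mu$ and the random-cluster measure. It is a Markov field on the graph whose sites are the vertices and edges of the torus, each edge forming a triangle with its endpoints. The moves below are defined for all $(x,\omega)$, including those of weight zero.
\smallskip

\emph{The circuit.} For $e=uv$, consider the open clusters of $u$ and $v$ after removing $e$. Call such a cluster \emph{small} if all edges incident to it lie in $B(e,2n)$. The \emph{edge move} at $e$ acts as follows.
\begin{itemize}
\item If neither cluster is small, open $e$ with probability $p\,\mathbf 1_{x_u=x_v}$, and close it otherwise.
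\item If the two clusters are equal and small, open $e$ with probability $p$, and close it otherwise.
\item In the remaining case, pick a small cluster by a fixed rule, say that of $u$. With probability $\hat p$, open $e$ and give this cluster the spin $x_v$. Otherwise close $e$ and give the cluster a uniform random spin.
\end{itemize}
The case that applies, and the cluster picked, are determined by $\omega$ off $e$. In each case the move samples the modified variables from their conditional law under $\pi$. It is therefore a conditional expectation, and so is symmetric. The same is true of the \emph{vertex move} at $u$, which gives a uniform random spin to the open cluster of $u$ if its diameter is at most $2n$, and otherwise does nothing.

Each move reads and changes only variables within distance $Cn$ of its location. By greedy colouring, the edge moves can be arranged in $Cn^d$ layers of range $Cn$, and so can the vertex moves. Order the edges by layer. Let $Q$ consist of $2n$ passes through all edge moves, followed by one pass through all vertex moves. The number $N$ of Lemma \ref{contract} is bounded by a power of $n$.
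\smallskip

\emph{The circuit forgets.} Decide the states of the edges with the uniform variables of Section \ref{IV}, and use the same random spins for all initial states. Let $\omega_t$ be the resulting edge process, and let $Z$ be the stationary random-cluster chain on the whole torus.

In the last two cases of the edge move, the probability of opening is the random-cluster one. In the first case it is at most $p$. If the first case occurs at $e'\in B(e,n)$, then both endpoints of $e'$ are connected to the boundary of $B(e,n)\subset B(e',2n)$, so the wired probability of opening is $p$. By induction on the updates,
\begin{equation}\label{dom}
\omega_t\le X_t^{+,B(e,n)}\quad\text{on }B(e,n),\text{ for all $e$, $t$ and all initial states.}
\end{equation}

For an edge $e_0$, let $\mathcal G(e_0)$ be the event that the following three conditions hold.
\begin{itemize}
\item[(i)] $X_t^{+,B(e,n)}(e)=X_t^{-,B(e,n)}(e)$ for all $e\in B(e_0,3n)$ and all integers $t\in[n,2n]$.
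\item[(ii)] At no stage between times $n$ and $2n$ does $Z$ contain an open path in $B(e_0,3n)$ joining two vertices at distance $n$.
\item[(iii)] The $+$ and $-$ chains in $B(e_0,n)$, started at time $n$ from the extreme configurations, agree at $e_0$ at time $2n$.
\end{itemize}
The chain $Z$ has the random-cluster law after each single update. Only $Cn^{d+1}$ updates matter in (ii), and connection probabilities on the torus are bounded by wired ones. A union bound gives
$$\PP(\mathcal G(e_0)^c)\le Cn^{2d+1}(a_n+e^{-cn}).$$

Suppose that $\mathcal G(e_0)$ holds. Since $Z$ lies between the $+$ and $-$ chains, (i) and \eqref{dom} give $\omega\le Z$ on $B(e_0,3n)$ at every stage between times $n$ and $2n$. By (ii), the first case of the edge move does not occur in $B(e_0,n)$ during this period. So $\omega$ lies between the two chains of (iii), and $\omega_{2n}(e_0)$ does not depend on the initial state.

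Let $u$ be an endpoint of $e_0$. By (ii), its cluster in $\omega_{2n}$ lies within distance $n$ of $u$. If $\mathcal G(e)$ holds for all $e\in B(e_0,n+1)$, this cluster does not depend on the initial state, and after the vertex moves neither does the spin at $u$.
\smallskip

\emph{Conclusion.} For two initial states that differ at one site, disagreements are confined to $N$ sites. Their mean number is thus at most $CNn^{3d+1}(a_n+e^{-cn})$. By Lemma \ref{mono}, this is less than $1/(4N)$ for some $n$ independent of the torus, and Lemma \ref{contract} applies to $\pi$.

Take $f$ depending only on the spins. For any set $B$ of vertices and edges, Jensen's inequality bounds $\Ent_Bf$, computed under $\pi$, by $\Ent_{B'}f$, computed under $\mu$, where $B'$ is the set of vertices in $B$. Hence $\Ent f\le CD_R(f)$ under $\mu$, with $C$ and $R$ independent of the torus. By \eqref{DR}, (L.S.I) holds uniformly on the tori. It passes to a limiting Gibbs measure on $\Z^d$, which is the only one by Theorems \ref{A} and \ref{B}(1).
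\end{proof}

\begin{remark}
For a general lattice model we have proved that (G.C) and (L.S.I) are equivalent and imply (W.M). We have not proved that (W.M) implies (L.S.I) for every lattice model in dimension $d\ge3$. Monotonicity, of the spins or of the random-cluster representation, was used only to produce a circuit satisfying the hypothesis of Lemma \ref{contract}. We do not know whether (W.M) alone provides one.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Book} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and geometry of Markov diffusion operators}. Springer, 2014.

\bibitem{BD} R. Bauerschmidt and B. Dagallier. Log-Sobolev inequality for near critical Ising models. \emph{Comm. Pure Appl. Math.} 77, 2024.

\bibitem{Bl} A. Blanca, P. Caputo, Z. Chen, D. Parisi, D. \v Stefankovi\v c and E. Vigoda. On mixing of Markov chains: coupling, spectral independence, and entropy factorization. \emph{Electron. J. Probab.} 27, 2022.

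\bibitem{BGL} S. Bobkov, I. Gentil and M. Ledoux. Hypercontractivity of Hamilton--Jacobi equations. \emph{J. Math. Pures Appl.} 80, 2001.

\bibitem{BG} S. Bobkov and F. G\"otze. Exponential integrability and transportation cost related to logarithmic Sobolev inequalities. \emph{J. Funct. Anal.} 163, 1999.

\bibitem{CMS} P. Caputo, F. M\"unch and J. Salez. Entropy and curvature: beyond the Peres--Tetali conjecture. \emph{Trans. Amer. Math. Soc.} 378, 2025.

\bibitem{CS} P. Caputo and J. Salez. Entropy factorization via curvature. arXiv preprint, 2024.

\bibitem{CG03} P. Cattiaux and A. Guillin. A criterion for Talagrand's quadratic transportation cost inequality. arXiv preprint, 2003.

\bibitem{CG06} P. Cattiaux and A. Guillin. On quadratic transportation cost inequalities. \emph{J. Math. Pures Appl.} 86, 2006.

\bibitem{DSS} J. Ding, J. Song and R. Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186, 2023.

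\bibitem{DGW} H. Djellout, A. Guillin and L. Wu. Transportation cost-information inequalities and applications to random dynamical systems and diffusions. \emph{Ann. Probab.} 32, 2004.

\bibitem{DRT} H. Duminil-Copin, A. Raoufi and V. Tassion. Sharp phase transition for the random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189, 2019.

\bibitem{GS} R. Gheissari and A. Sinclair. Spatial mixing and the random-cluster dynamics on lattices. \emph{Random Structures Algorithms} 64, 2024.

\bibitem{Go} N. Gozlan. Transport-entropy inequalities on the line. \emph{Electron. J. Probab.} 17, 2012.

\bibitem{GRS} N. Gozlan, C. Roberto and P.-M. Samson. From concentration to logarithmic Sobolev and Poincar\'e inequalities. \emph{J. Funct. Anal.} 260, 2011.

\bibitem{Gr} G. Grimmett. \emph{The random-cluster model}. Springer, 2006.

\bibitem{HS} M. Harel and Y. Spinka. Finitary codings for the random-cluster model and other infinite-range monotone models. \emph{Electron. J. Probab.} 27, 2022.

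\bibitem{MO} F. Martinelli and E. Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region, I and II. \emph{Comm. Math. Phys.} 161, 1994.

\bibitem{MOS} F. Martinelli, E. Olivieri and R. Schonmann. For 2-D lattice spin systems weak mixing implies strong mixing. \emph{Comm. Math. Phys.} 165, 1994.

\bibitem{Ma} K. Marton. An inequality for relative entropy and logarithmic Sobolev inequalities in Euclidean spaces. \emph{J. Funct. Anal.} 264, 2013.

\bibitem{Mi} E. Milman. Isoperimetric and concentration inequalities: equivalence under curvature lower bound. \emph{Duke Math. J.} 154, 2010.

\bibitem{Ott} S. Ott. Weak mixing and analyticity of the pressure in the Ising model. \emph{Comm. Math. Phys.} 377, 2020.

\bibitem{OV} F. Otto and C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173, 2000.

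\bibitem{Sh} S. Shlosman. Uniqueness and half-space nonuniqueness of Gibbs states in Czech models. \emph{Theoret. and Math. Phys.} 66, 1986.

\bibitem{SZ} D. Stroock and B. Zegarlinski. The equivalence of the logarithmic Sobolev inequality and the Dobrushin--Shlosman mixing condition. \emph{Comm. Math. Phys.} 144, 1992; The logarithmic Sobolev inequality for discrete spin systems on a lattice. \emph{Ibid.} 149, 1992.

\bibitem{Wa} F.-Y. Wang. Logarithmic Sobolev inequalities on noncompact Riemannian manifolds. \emph{Probab. Theory Related Fields} 109, 1997.

\end{thebibliography}

\end{document}
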